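# Volume polynomials and their preservers depend on the characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grund, Huh, Michałek, Süss and Wang proved that the differential operators preserving volume polynomials over a field $k$ are the covolume polynomials over $k$. They left open whether these classes depend on $k$. We show that they do: the basis generating polynomial of a finite projective plane is never a limit of volume polynomials of complex projective varieties. We also show that every rational interior point of the set of volume polynomials is realizable. Together these results extend the preserver theorem to pairs of fields and strengthen its conclusion.

## 1. Introduction

Fields are algebraically closed and varieties are irreducible. A *realizable volume polynomial over $k$* is a form
$$\frac{\lambda}{d!}\,(x_1L_1+\dots+x_nL_n)^d,$$
where $\lambda\in\mathbb Q_{\ge0}$ and the $L_i$ are semiample divisors on a $d$-dimensional projective variety over $k$. A *volume polynomial over $k$* is a limit of such forms. We write $\mathbb V^d_n(k)$ for the set of volume polynomials of degree $d$ in $n$ variables. Its interior is taken in the space of all real forms of degree $d$ in $n$ variables.

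A form $g(\partial)$ with exponents bounded by $\mu$ is a *(realizable) covolume polynomial* if $g(\partial)\,x^\mu/\mu!$ is a (realizable) volume polynomial. All these notions depend only on the characteristic of $k$ [GHMSW, Proposition 2.10].

### Previous results

The main theorem of [GHMSW] (Theorem 1.3 and Corollary 1.4) is the following.

> A form $g(\partial)$ preserves realizable volume polynomials over $k$ if and only if it is a realizable covolume polynomial over $k$. It preserves volume polynomials over $k$ if and only if it is a covolume polynomial over $k$.

Ross, Süss and Wannerer [RSW, Theorem 1.2] had proved the field-free analogue: $g$ preserves Lorentzian polynomials if and only if $g(\partial)x^\mu$ is Lorentzian.

Two questions are left open in [GHMSW, §1 and Example 5.5].

1. Does $\mathbb V^d_n(k)$ depend on $k$?
2. Is the basis generating polynomial of the Fano plane a volume polynomial outside characteristic $2$?

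There is no dependence on $k$ when $n=2$ [H, Theorem 21] or $d=2$ [HHMWW, Theorem 1.8]. The recent correlation inequalities of Huh, Michałek, Wang and Xiao [HMWX] hold over every field.

The *realizable* classes are known to depend on the characteristic, because the support of a realizable volume polynomial is an algebraic polymatroid [GHMSW, §5]. See [G] for recent results of this kind. Such arguments say nothing about limits, since every volume polynomial is a limit of realizable ones with full support. To my knowledge, both questions have remained open.

### New results

Let $\Pi$ be a finite projective plane of order $q\ge2$, not necessarily Desarguesian. A *basis* is a set of three noncollinear points. Put
$$f_\Pi=\sum_{\{i,j,k\}\text{ a basis}}x_ix_jx_k .$$

**Theorem A.** *The cubic $f_\Pi$ is not a volume polynomial over any field of characteristic zero.*

**Theorem B.** *For every field $k$, the set $\mathbb V^d_n(k)$ is the closure of its interior. Every interior point with rational coefficients is a realizable volume polynomial over $k$.*

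These give the following extension of the preserver theorem.

**Theorem C.** *Let $k,k'$ be fields with $\operatorname{char}k'\in\{0,\operatorname{char}k\}$, and let $g\in\mathbb Q[\partial_1,\dots,\partial_r]$ be a nonzero form. The following are equivalent.*

1. *The characteristics agree and $g$ is a covolume polynomial over $k$.*
2. *The operator $g$ maps all volume polynomials over $k$ to volume polynomials over $k'$.*
3. *For all $d$ and all $n\ge r$, the operator $g$ maps the rational interior points of $\mathbb V_n^d(k)$ to realizable volume polynomials over $k'$.*

In (3) the image is realizable even though $g$ is not assumed realizable.

**Corollary D.** *Let $p$ be a prime, $\Pi=\mathbb P^2(\mathbb F_p)$ and $n=p^2+p+1$.*

1. *The operator $g_p=\sum_{I\text{ a basis}}\prod_{i\notin I}\partial_i$ preserves Lorentzian polynomials, and it preserves volume polynomials in characteristic $p$. It does not preserve volume polynomials in characteristic zero.*
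2. *The set $\mathbb V^3_n(\overline{\mathbb F}_p)\setminus\mathbb V_n^3(\mathbb C)$ has nonempty interior.*

This answers the first question, in the smallest possible degree, and it answers the second in characteristic zero. I do not compare two different positive characteristics, and I do not decide whether $\mathbb V^d_n(\mathbb C)\subseteq\mathbb V^d_n(\overline{\mathbb F}_p)$.

### Method

Suppose that complex threefolds approximate $f_\Pi$. In §2 we replace their divisor classes by effective divisors that satisfy a triangle inequality along each line of $\Pi$. In §3 we compute the volume of the maximum of these divisors. In §4 we use its sections to build vectors that contradict the spectrum of the incidence graph of $\Pi$.

Several tools are adapted from earlier work. Lemma 1 is a restriction argument in the style of the Morse inequalities of Demailly and Siu. Lemma 2 is a form of the Sturmfels–Tevelev multiplicity formula. Section 4 uses Kempf–Ness convexity as in [KLM], and a spectral comparison in the spirit of Forster [F] and Izeki–Nayatani [IN]. Section 5 specializes general points to a complete intersection, a device familiar from work on Seshadri constants.

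We use standard facts on nef divisors from [L]. On a threefold, the product of two nef divisors and an effective divisor is nonnegative. Hence products of nef divisors are monotone in each factor. We write $A\le B$ when $B-A$ is effective.

## 2. From intersection numbers to effective divisors

**Lemma 1.** *Let $A,B$ be ample $\mathbb Q$-divisors on a smooth complex projective threefold $X$. Put*
$$b=\frac{A^2B}{A^3},\qquad \beta=b^2-\frac{AB^2}{A^3}.$$
*If $s>b$ is rational and $(s-b)^3>3s\beta$, then $sA-B$ is big.*

*Proof.* Scale $A$ and $B$ by the same integer so that both are very ample. Choose a smooth surface $S\in|A|$ and a smooth hyperplane section $C$ of $S$. Let $m$ be large with $sm\in\mathbb Z$, and put $F_j=\mathcal O_X(jA-mB)$ for $0\le j\le sm$. The restriction sequence gives
$$(h^0-h^1)(F_j)\ge(h^0-h^1)(F_{j-1})+(h^0-h^1)(F_j|_S).$$
By Kodaira vanishing, $(h^0-h^1)(F_0)=0$.

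Riemann–Roch gives, uniformly in $j$,
$$\chi(F_j|_S)=\tfrac12A^3\big((j-bm)^2-\beta m^2\big)+O(m).$$
Apply Serre duality and restrict repeatedly to $C$. Since $h^0(C,L)\le(\deg L+1)_+$, we get
$$h^2(F_j|_S)\le\sum_{r\ge0}\big(K_SC+(bm-j-r)A^3+1\big)_+=\tfrac12A^3(bm-j)_+^2+O(m).$$
Thus $(h^0-h^1)(F_j|_S)\ge\frac12A^3\big((j-bm)_+^2-\beta m^2\big)+O(m)$. Summing over $j$ gives
$$h^0(F_{sm})\ge\tfrac16A^3\big((s-b)^3-3s\beta\big)m^3+O(m^2).\qquad\square$$

**In §§2–4 we assume that $f_\Pi$ is a volume polynomial over $\mathbb C$, and derive a contradiction.**

Resolve the approximating threefolds and add small ample divisors. We obtain a sequence of smooth projective threefolds $X$, ample $\mathbb Q$-divisors $(L_i)_{i\in\Pi}$ and numbers $N>0$ such that
$$L_iL_jL_k=\begin{cases}N+o(N)&\text{if }\{i,j,k\}\text{ is a basis},\\ o(N)&\text{otherwise.}\end{cases}\tag{1}$$
Repeated indices are allowed. We suppress the index of the sequence. A quantity is $o(N)$ if its ratio to $N$ tends to zero along the sequence, and $O(N)$ if that ratio is bounded.

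For a line $\ell$, put
$$A_\ell=\sum_{i\notin\ell}L_i,\qquad B_\ell=(q-1)\sum_{i\in\ell}L_i.$$
Counting ordered bases, the ratios of $A_\ell^3$, $A_\ell^2B_\ell$ and $A_\ell B_\ell^2$ to $N$ tend respectively to
$$q^2(q^2-1)(q^2-q),\qquad (q-1)\,q^2(q^2-1)\,q,\qquad (q-1)^2(q+1)q\cdot q^2 .$$
These three numbers are equal, so $b\to1$ and $\beta\to0$ in Lemma 1. Hence there are positive rationals $\varepsilon\to0$ and effective $\mathbb Q$-divisors
$$Y_\ell\sim_{\mathbb Q}q^{-2}\big((1+\varepsilon)A_\ell-B_\ell\big).$$

Define $D_i=\sum_{\ell\not\ni i}Y_\ell$. There are $q^2$ lines missing $i$, and $q$ of them contain a given point $j\ne i$. Therefore
$$D_i\sim_{\mathbb Q}(1+\varepsilon)L_i+\varepsilon\,\frac{q-1}{q}\sum_{j\ne i}L_j.$$
So the $D_i$ are ample, effective, and satisfy (1).

If $i,j,k$ are distinct and collinear, every line missing $k$ misses $i$ or $j$. Hence
$$D_k\le D_i+D_j\qquad\text{for distinct collinear } i,j,k.\tag{2}$$
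Given a basis $\{a,b,c\}$ and a point $k\neq a$, intersect the lines $ak$ and $bc$. Two applications of (2) give
$$D_k\le D_a+D_b+D_c\qquad\text{for every point $k$ and every basis }\{a,b,c\}.\tag{3}$$

Multiply all $D_i$ by one integer so that they are integral and basepoint-free, and rescale $N$. Then pull back to a log resolution of $\sum D_i$ and of all the ideals $\mathcal O(-D_i)+\mathcal O(-D_j)$. Properties (1)–(3) persist, and in addition:

- the $D_i$ are basepoint-free, and all their triple products are positive;
- the support $\bigcup_aE_a$ of $\sum D_i$ has simple normal crossings;
- near each point of $X$, the divisors $D_i$ are totally ordered.

For $S\subseteq\Pi$, let $D_S$ be the coefficientwise maximum of the $D_i$ with $i\in S$, and let $D_\varnothing=0$. By the last property, $\mathcal O(D_S)=\sum_{i\in S}\mathcal O(D_i)$ inside the function field $K=\mathbb C(X)$, for $S\ne\varnothing$. So every $D_S$ is basepoint-free. The same property shows that $D_{S\cup S'}-D_S$ and $D_{S\cup S'}-D_{S'}$ have disjoint supports, so
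$$(D_{S\cup S'}-D_S)(D_{S\cup S'}-D_{S'})=0.\tag{4}$$

Choose general elements $u_i\in H^0(X,D_i)\subset K$. For a three-element set $I=\{i,j,k\}$ we have
$$[K:\mathbb C(u_i,u_j,u_k)]=d_I:=D_iD_jD_k.\tag{5}$$
Indeed, the constants lie in $H^0(X,D_i)$. By Bertini's theorem, the general fibre of $(u_i,u_j,u_k)$ on $X\setminus\bigcup E_a$ therefore consists of $d_I$ reduced points.

## 3. The volume of the maximum

**Proposition.** *The divisor $H=D_\Pi$ satisfies $H^3=N+o(N)$.*

Fix four points of $\Pi$, no three collinear, and call them $1,3,5,7$. Define three further points by intersecting lines:
$$2=13\cap57,\qquad4=15\cap37,\qquad6=17\cap35.$$
Write $M=D_{\{3,5,7\}}=\sum_a h_aE_a$. By (3), every $h_a$ is positive.

Put $Z_a=h_aE_a$. For a real function $\varphi$ on the set of indices $a$, put $[\varphi]=\sum_a\varphi_aZ_a$. Define functions $p_i$ by $[p_i]=D_i$. Then $[1]=M$ and $0\le p_i\le3$.

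Two distinct indices form an *edge*, and three form a *triangle*, if the corresponding components have a common point. Since the $D_i$ are locally totally ordered,
$$\text{on each edge or triangle, one of }p_3,p_5,p_7\text{ is identically }1.\tag{6}$$
The wedge $\varphi\wedge\psi$ is the function $\varphi_a\psi_b-\varphi_b\psi_a$ of two indices. A triple wedge is the analogous $3\times3$ determinant. For $I=\{i,j,k\}$ put $\tau_I=p_i\wedge p_j\wedge p_k$, which is defined up to sign. For a triangle $T=\{a,b,c\}$ put $w_T=Z_aZ_bZ_c>0$.

### 3.1. An estimate on triangles

Let $p(a)=(p_i(a))_{i\in\Pi}\in\mathbb R^\Pi$. For a triangle $T$, let $\nu_T$ be the law of $v=\sum_{a\in T}\lambda_ap(a)$, where $\lambda$ is uniform on the standard triangle.

**Lemma 2.** *For every three-element set $I$ and every open cone $C\subseteq\mathbb R^I$,*
$$\sum_Tw_T\,\tau_I(T)^2\,\nu_T(v_I\in C)\le6\,d_I\operatorname{vol}\big(C\cap[0,3]^I\big).$$

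*Proof.* Take $y\in\mathbb R_{>0}^I$ with $\mathbb Q$-linearly independent coordinates. There is a unique valuation of $\mathbb C(u_i:i\in I)$, trivial on $\mathbb C$, that gives each $u_i$ the value $-y_i$.

Suppose that $T=\{a,b,c\}$ has $\tau_I(T)\ne0$, and that $y$ lies in the open cone spanned by $p(a)_I,p(b)_I,p(c)_I$. At each point of $E_a\cap E_b\cap E_c$, the function $u_i$ is a unit times a monomial with exponents $-h_ap_i(a),-h_bp_i(b),-h_cp_i(c)$. So a monomial valuation centred at that point extends our valuation. Its ramification index is $h_ah_bh_c|\tau_I(T)|$.

Different centres give different extensions, and the sum of the ramification indices is at most the degree (5). Thus $\sum w_T|\tau_I(T)|\le d_I$, summed over those $T$ whose cone contains $y$.

Integrate this over $y\in C\cap[0,3]^I$. The simplex with vertices $0,p(a)_I,p(b)_I,p(c)_I$ lies in the cube, and its intersection with $C$ has volume $\frac16|\tau_I(T)|\,\nu_T(v_I\in C)$. The lemma follows. $\square$

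**Lemma 3.** *For distinct $j,k\in\{2,4,6\}$, we have $\sum_Tw_T\,|\tau_{1jk}(T)\,\tau_{357}(T)|=o(N)$.*

*Proof.* Let $\Omega$ be the compact space of pairs $(v,\Lambda)$ such that

- $\Lambda\subset\mathbb R^\Pi$ is a three-dimensional subspace and $v\in\Lambda\cap[0,3]^\Pi$;
- $\max(v_3,v_5,v_7)=1$;
- $v_k\le v_i+v_j$ for all distinct collinear $i,j,k$.

Let $\sigma_I(\Lambda)$ be the absolute values of the Plücker coordinates, normalized so that $\sum\sigma_I^2=1$. Put $|\tau|^2=\sum_I\tau_I^2$. When $|\tau(T)|\ne0$, let $\Lambda_T$ be the span of the $p(a)$ with $a\in T$. By (2) and (6),
$$\mu=\frac1N\sum_{T:\,|\tau(T)|\neq0}w_T\,|\tau(T)|^2\;\nu_T\otimes\delta_{\Lambda_T}$$
is a measure on $\Omega$. Its mass is bounded by Lemma 2. It suffices to show that $\sigma_{1jk}\sigma_{357}=0$ almost everywhere for every weak subsequential limit $\mu_\infty$.

If $I$ is collinear, Lemma 2 and (1) give $\int\sigma_I^2\,d\mu_\infty=0$. If $I$ is a basis, they give
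$$\int_{v_I\in C}\sigma_I^2\,d\mu_\infty\le6\operatorname{vol}(C\cap[0,3]^I)$$
for every open cone $C$. For a basis $I$ we have $v_I\ne0$ on $\Omega$, by the argument for (3). A hyperplane minus the origin lies in open cones whose volume in the cube is arbitrarily small. So almost every $(v,\Lambda)$ has the following property:

> $\sigma_I=0$ whenever $I$ is collinear, or $v_I$ has a zero coordinate, or $v_I$ has two equal coordinates.

Fix such a pair, and let $z_i\in\Lambda^*$ be the coordinate functionals. They span $\Lambda^*$. Hence $v_i=0$ forces $z_i=0$, and $v_i=v_{i'}>0$ forces $z_i$ and $z_{i'}$ to be nonzero and proportional.

Suppose that $v_l=0$ for some $l$, and choose a line $\ell\not\ni l$. For $i\ne l$, the point $i'=li\cap\ell$ has $v_{i'}=v_i$ by the triangle inequalities. Then all the $z_i$ lie in the span of those indexed by $\ell$. That span has dimension at most two, a contradiction.

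So all $z_i$ are nonzero, and $i\mapsto z_i$ defines a map $\Pi\to\mathbb P(\Lambda^*)\cong\mathbb P^2(\mathbb R)$ that preserves collinearity. Any two lines of $\Pi$ meet. The image therefore contains the intersection point of any two distinct lines that it spans. Four points in general position generate a copy of $\mathbb P^2(\mathbb Q)$ under this operation. The image is finite, so it contains no such four points.

Now assume $\sigma_{357}\ne0$. Then $z_1$ lies on one of the three lines spanned by $z_3,z_5,z_7$. By symmetry we may assume that it lies on $z_3z_5$.

- If $z_1\notin\{z_3,z_5\}$, the collinear triples $123$, $145$ and $356$ put $z_2,z_4,z_6$ on the same line.
- Otherwise we may assume $z_1=z_3$. Then $z_4\in z_1z_5\cap z_3z_7$ and $z_6\in z_1z_7\cap z_3z_5$, so $z_4=z_6=z_1$.

In both cases $z_1,z_2,z_4,z_6$ are collinear, so $\sigma_{1jk}=0$. $\square$

### 3.2. Estimates on edges

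For antisymmetric functions $\alpha,\alpha'$ of two indices, put
$$\langle\alpha,\alpha'\rangle_i=\sum_{a<b}(D_iZ_aZ_b)\,\alpha_{ab}\,\alpha'_{ab}.$$
Only edges contribute, and the form is positive semidefinite because $D_i$ is nef. Put $(\delta\varphi)_{ab}=\varphi_a-\varphi_b$. Direct expansion gives
$$\langle\delta\varphi,\delta\psi\rangle_i=D_i\big([\varphi\psi]M-[\varphi][\psi]\big),\tag{7}$$
$$(\varphi\wedge\psi)_{ab}=\psi_a(\delta\varphi)_{ab}-\varphi_a(\delta\psi)_{ab}.\tag{8}$$

**Lemma 4.** *For all points $i,l,l'$, both $\|\delta p_l\|_i^2$ and $\|p_l\wedge p_{l'}\|_i^2$ are $O(N)$. If $i,j,k$ are distinct and collinear, then*
$$\|p_l\wedge(p_j-p_k)\|_i^2=o(N).$$

*Proof.* By (7), $\|\delta p_l\|_i^2\le9D_iM^2=O(N)$. The bound on $p_l\wedge p_{l'}$ then follows from (8).

For the last assertion put $\varphi=p_l$, $\psi=p_j-p_k$ and $\rho=p_i$. By (2) we have $|\psi|\le\rho$, so $\psi^2\le3\rho$. By (7) and (1),
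$$\|\delta\psi\|_i^2\le3D_i^2M-D_i(D_j-D_k)^2=o(N).$$
Next, $(\rho_a+\rho_b)(\delta\varphi)^2=2\,\delta(\rho\varphi)\,\delta\varphi-\delta\rho\,\delta(\varphi^2)$. So (7) gives
$$\sum_{a<b}(D_iZ_aZ_b)(\rho_a+\rho_b)(\delta\varphi)_{ab}^2=D_i\big([\rho\varphi^2]M-2[\rho\varphi][\varphi]+[\rho][\varphi^2]\big)\le18D_i^2M=o(N).$$
These two estimates bound the two terms of (8). $\square$

**Lemma 5.** *We have $D_1M^2\le N+o(N)$.*

*Proof.* Put $s=1-p_3$ and $t=1-p_5$, both with values in $[0,1]$. Put
$$\omega=s\wedge t,\qquad\omega'=(p_7-p_3)\wedge(p_7-p_5)=(p_7-p_3)\wedge(p_3-p_5).$$
By (6), on each edge $\omega$ equals $0$ or $\omega'$. Lemma 4, applied to the collinear triples $257$, $347$ and $356$, gives
$$\|\omega\|_i^2=o(N)\qquad\text{for } i=2,4,6.\tag{9}$$

*Step 1: the same holds for $i=1$.* For any functions $\varphi_1,\varphi_2,\varphi_3$,
$$\sum_Tw_T\,(\varphi_1\wedge\varphi_2\wedge\varphi_3)(T)\,(1\wedge s\wedge t)(T)=\sum_{\rm cyclic}\ \sum_{a<b}\big([\varphi_1]Z_aZ_b\big)(\varphi_2\wedge\varphi_3)_{ab}\,\omega_{ab}.\tag{10}$$
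To see this, write the left side as one sixth of a sum over all ordered triples; repeated indices contribute zero. Since $(1\wedge s\wedge t)_{abc}=\omega_{ab}+\omega_{bc}+\omega_{ca}$, the left side equals
$$\sum_{a<b}\omega_{ab}\sum_c(Z_aZ_bZ_c)\,(\varphi_1\wedge\varphi_2\wedge\varphi_3)_{cab}.$$
Expanding the determinant along the index $c$ gives (10).

Take $\varphi_1=p_1$, $\varphi_2=p_6-p_2$ and $\varphi_3=p_6-p_4$. Their triple wedge is a signed sum of $\tau_{124},\tau_{126},\tau_{146}$. By (6), $|1\wedge s\wedge t|\le|\tau_{357}|$ on each triangle. So the left side of (10) is $o(N)$ by Lemma 3.

On the right side, the terms involving $D_2,D_4,D_6$ are $o(N)$ by (9), Lemma 4 and Cauchy–Schwarz. Hence $\langle\varphi_2\wedge\varphi_3,\omega\rangle_1=o(N)$. Lemma 4, applied to the triples $123$, $145$ and $167$, gives $\|\varphi_2\wedge\varphi_3-\omega'\|_1^2=o(N)$. Therefore
$$\|\omega\|_1^2=\langle\omega',\omega\rangle_1=o(N).$$

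*Step 2: $D_1[s][t]\le o(N)$.* Fix $\eta>0$ and put $\theta=s/(s+t+\eta)$. Then $|\delta\theta|\le(|\delta s|+|\delta t|)/\eta$, so Step 1 and Lemma 4 give
$$D_1\big([\theta s][t]-[s][\theta t]\big)=\langle\delta\theta,\omega\rangle_1=o(N).$$
We have $[s]=M-D_3$ and $[t]=M-D_5$, with $D_3$ and $D_5$ nef. Also $\theta t+(1-\theta)s\le2\min(s,t)+\eta$. Consequently
$$\begin{aligned}D_1[s][t]&=D_1\big([s][\theta t]+[(1-\theta)s][t]\big)+o(N)\\&\le D_1M\,[\theta t+(1-\theta)s]+o(N)\\&\le2D_1M(M-D_{\{3,5\}})+\eta D_1M^2+o(N).\end{aligned}$$
By (4), and by (3) for the basis $\{1,3,7\}$,
$$D_1M(M-D_{\{3,5\}})=D_1D_7(M-D_{\{3,5\}})\le D_1D_7(D_1+D_7)=o(N).$$
Since $\eta$ is arbitrary and $D_1M^2=O(N)$, Step 2 follows.

Finally, $M\le D_1+D_3+D_5$ by (3), so
$$D_1M^2=D_1[s][t]+D_1M(D_3+D_5)-D_1D_3D_5\le 2N-N+o(N).\qquad\square$$

### 3.3. Proof of the Proposition

Let $i,j,k$ be distinct collinear points, and let $l$ lie off their line. Put $A=D_{\{i,j,k\}}$, $B=D_l$ and $P=D_{\{i,j,k,l\}}$.

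Apply Lemma 5 with $1=l$, $3=i$, $5=j$, and with $7$ a third point of the line $lk$. By (2) we have $A\le M+B$, so $A^2B\le N+o(N)$. By (1), each of $A^3$, $AB^2$ and $B^3$ is $o(N)$. Using $(P-A)(P-B)=0$ and $P\le A+B$, we obtain
$$P^3=P(A^2+AB+B^2)-A^2B-AB^2\le A^3+A^2B+AB^2+B^3\le N+o(N).\tag{11}$$

Call $S\subseteq\Pi$ *good* if it contains a basis and $D_S^3\le N+o(N)$. Good sets exist by (11).

Suppose that $S$ is good and that $k\notin S$ lies on the line through two points $i,j\in S$. Choose $l\in S$ off that line, take $P$ as above, and put $Q=D_{\{i,j,l\}}$. Then $Q^3\ge D_iD_jD_l=N+o(N)$. Since $Q\le D_S$ and $Q\le P$, we have $D_{S\cup\{k\}}\le D_S+P-Q$. Hence
$$Q^2D_{S\cup\{k\}}\le D_S^3+P^3-Q^3\le N+o(N).$$
The Khovanskii–Teissier inequality says that $(Q^3)^2D^3\le(Q^2D)^3$ for nef $Q$ and $D$. It shows that $S\cup\{k\}$ is good.

Repeatedly adding points on lines generates all of $\Pi$ from a basis, so $\Pi$ is good. The reverse bound $H^3\ge N+o(N)$ follows from monotonicity. $\square$

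## 4. Proof of Theorem A

### 4.1. Filtrations

In this section a *flat* is the empty set, a point or a line of $\Pi$. Their ranks are $0,1,2$. Put $V=H^0(X,mH)\subset K$. For a flat $F$ and $t\in[0,1]$, put
$$V_F(t)=H^0\big(X,(m-r)H+rD_F\big),\qquad r=\lceil tm\rceil.$$
This is a decreasing filtration of $V$. For each $X$ we take $m$ so large and divisible that the errors below caused by the finiteness of $m$ tend to zero along the sequence. They are uniform in the filtration parameters, because the functions involved are monotone and have continuous limits.

Given flats $F,G$, choose a basis $I$ with $|I\cap F|=\operatorname{rk}F$ and $|I\cap G|=\operatorname{rk}G$. Let $(\xi_0,(\xi_j)_{j\in I})$ be uniform on the standard three-simplex. Put
$$W_F=\xi_0+\sum_{j\in I\cap F}\xi_j,\qquad W_G=\xi_0+\sum_{j\in I\cap G}\xi_j.$$

**Lemma 6.** *Uniformly for $s,t\in[0,1]$,*
$$\frac{\dim\big(V_F(s)\cap V_G(t)\big)}{\dim V}=\Pr(W_F\ge s,\ W_G\ge t)+o(1).$$

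*Proof.* By the Proposition, $\dim V=(1+o(1))Nm^3/6$. The number $H^{3-j}D_F^j$ is at most $H^3$, and by (1) it is $o(N)$ when $j>\operatorname{rk}F$. Asymptotic Riemann–Roch for nef divisors gives
$$\frac{\dim V_F(s)}{\dim V}\le\sum_{j\le\operatorname{rk}F}\binom3js^j(1-s)^{3-j}+o(1)=\Pr(W_F\ge s)+o(1),\tag{12}$$
and likewise for $G$.

By (5), $K$ has a basis $y_1,\dots,y_{d_I}$ over $\mathbb C(u_j:j\in I)$, with $d_I=N+o(N)$. Since $H$ is big, we may multiply this basis by a common function so that it lies in $H^0(X,m_0H)$ for some $m_0$ independent of $m$. The functions
$$y_c\prod_{j\in I}u_j^{\gamma_j},\qquad 1\le c\le d_I,\quad\gamma\in\mathbb Z_{\ge0}^I,\quad|\gamma|\le m-m_0,$$
are linearly independent elements of $V$. There are $(1+o(1))\dim V$ of them.

Such a function has poles bounded by $m_0H+\sum\gamma_jD_j$. It therefore lies in $V_F(r/m)$ for $r=m-m_0-\sum_{j\in I\setminus F}\gamma_j$, and similarly for $G$. Counting lattice points gives
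$$\frac{\dim(V_F(s)\cap V_G(t))}{\dim V}\ge\Pr(W_F\ge s\text{ and }W_G\ge t)-o(1),$$
$$\frac{\dim(V_F(s)+V_G(t))}{\dim V}\ge\Pr(W_F\ge s\text{ or }W_G\ge t)-o(1).$$
By (12), the sum of the left sides is at most the sum of the two probabilities plus $o(1)$. So both inequalities are equalities up to $o(1)$. $\square$

The simplex coordinates have variance $3/80$ and pairwise covariance $-1/80$. So $c(F,G):=80\operatorname{Cov}(W_F,W_G)$ takes the following values, where $i$ is a point and $\ell$ is a line.

| $(F,G)$ | $(\varnothing,\varnothing)$ | $(i,i)$ | $(\ell,\ell)$ | $(\varnothing,i)$ | $(\varnothing,\ell)$ | $i\in\ell$ | $i\notin\ell$ |
|---|---|---|---|---|---|---|---|
| $c(F,G)$ | $3$ | $4$ | $3$ | $2$ | $1$ | $2$ | $-2$ |

### 4.2. Choosing a Hermitian metric

Let $h$ be a Hermitian metric on $V$, and write $P_U$ for the orthogonal projection onto a subspace $U$. Give the self-adjoint operators the inner product $\langle A,B\rangle=80\operatorname{tr}(AB)/\dim V$. Define
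$$A_F=\int_0^1\Big(P_{V_F(t)}-\frac{\dim V_F(t)}{\dim V}\,\mathrm{Id}\Big)\,dt.$$
We always have $\operatorname{tr}(P_UP_{U'})\ge\dim(U\cap U')$. Equality holds if $U$ and $U'$ are spanned by subsets of one orthonormal basis. Integrating Lemma 6 gives, uniformly in $h$,
$$\langle A_F,A_G\rangle\ge c(F,G)+o(1).\tag{13}$$
Equality holds in (13) if an orthonormal basis splits both filtrations. In particular it holds for every $h$ when $F=G$.

**Lemma 7.** *Let $n=q^2+q+1$. The metrics $h$ can be chosen so that*
$$\Big\|\frac1n\Big(\sum_iA_i+\sum_\ell A_\ell\Big)\Big\|^2\le3+o(1).$$

*Proof.* With the inner product above, the Hermitian metrics on $V$ form a complete Riemannian manifold. Its geodesics are $h_r(v,w)=h(e^{r\Theta}v,w)$, where $\Theta$ is self-adjoint for $h$.

For a subspace $U$ with a fixed basis, $\det(h_r|_U)$ is a positive combination of exponentials in $r$. So $\log\det(h_r|_U)$ is convex in $r$. Its derivative at $0$ is $\operatorname{tr}(P_U\Theta)$, and it is affine if $U=V$. Hence
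$$\Phi_F(h)=\frac{80}{\dim V}\int_0^1\Big(\log\det(h|_{V_F(t)})-\frac{\dim V_F(t)}{\dim V}\log\det h\Big)dt$$
is geodesically convex and has gradient $A_F$.

Let $i\notin\ell$. Any two filtrations have a common splitting basis. Take the metric that makes such a basis for $V_i$ and $V_\ell$ orthonormal. At this metric, the equality case of (13) gives
$$\|A_i+A_\ell\|^2=4+3-2\cdot2+o(1)=3+o(1).$$
Fix a base metric $h_0$. By convexity, there are numbers $\kappa=\sqrt3+o(1)$ and $C$, independent of $h$, such that
$$\Phi_i(h)+\Phi_\ell(h)\ge-C-\kappa\operatorname{dist}(h,h_0)$$
for all $h$ and all nonincident pairs. Averaging over these pairs gives the same bound for $\Phi=\frac1n(\sum_i\Phi_i+\sum_\ell\Phi_\ell)$.

For any $\kappa'>\kappa$, the function $\Phi+\kappa'\operatorname{dist}(\cdot,h_0)$ therefore attains its minimum. At a minimum point, $\|\nabla\Phi\|\le\kappa'$. Take $\kappa'=\kappa+o(1)$. $\square$

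### 4.3. The contradiction

Use the metrics of Lemma 7, and pass to a subsequence along which the Gram matrices of the $A_F$ converge. We obtain vectors $a_F$ in a Euclidean space with
$$\|a_\varnothing\|^2=3,\qquad\|a_i\|^2=4,\qquad\|a_\ell\|^2=3,$$
$$\langle a_\varnothing,a_i\rangle\ge2,\qquad\langle a_\varnothing,a_\ell\rangle\ge1,\qquad\langle a_i,a_\ell\rangle\ge2\quad\text{for } i\in\ell.$$
Moreover, $\bar a=\frac1n(\sum a_i+\sum a_\ell)$ satisfies $\|\bar a\|^2\le3$.

Since $\langle\bar a,a_\varnothing\rangle\ge3$, Cauchy–Schwarz forces $\bar a=a_\varnothing$. It also forces $\langle a_\varnothing,a_i\rangle=2$ and $\langle a_\varnothing,a_\ell\rangle=1$ for all $i$ and $\ell$. Put $b_i=a_i-\frac23a_\varnothing$ and $b_\ell=a_\ell-\frac13a_\varnothing$. Then
$$\|b_i\|^2=\|b_\ell\|^2=\tfrac83,\qquad\langle b_i,b_\ell\rangle\ge\tfrac43\quad\text{for } i\in\ell,\qquad\sum_ib_i+\sum_\ell b_\ell=0.$$

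The incidence matrix $J$ of $\Pi$ satisfies $JJ^{\mathsf T}=q\,\mathrm{Id}+\mathbf 1\mathbf 1^{\mathsf T}$. So the adjacency matrix of the incidence graph has largest eigenvalue $\sqrt q$ on functions with sum zero. Applying this to each coordinate of the vectors $b_F$ gives
$$2n(q+1)\cdot\tfrac43\ \le\ 2\sum_{i\in\ell}\langle b_i,b_\ell\rangle\ \le\ \sqrt q\cdot2n\cdot\tfrac83,$$
where the middle sum runs over all incident pairs. Thus $q+1\le2\sqrt q$, which is false for $q\ge2$.

This proves Theorem A over $\mathbb C$. By [GHMSW, Proposition 2.10], it holds over every field of characteristic zero. $\square$

## 5. Proof of Theorem B

For $d\le1$ the volume polynomials are the forms with nonnegative coefficients, and the theorem is clear. Let $d\ge2$.

Say that a form has *ample type* if it equals $\lambda(\sum x_iL_i)^d$, with $\lambda\in\mathbb Q_{>0}$ and ample divisors $L_i$ on a $d$-dimensional projective variety $X$ over $k$. Such forms are realizable, and they are dense in $\mathbb V^d_n(k)$.

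Fix linear forms $m_j=\sum_im_{ij}x_i$, for $1\le j\le s$, with positive rational coefficients, whose $d$-th powers are a basis of the forms of degree $d$. Let $\mathbf e_i$ be the unit vectors.

**Lemma 8.** *Let $f$ have ample type. Let $c_1,\dots,c_s$ be positive rationals with $c_j\le f(\mathbf e_i)/(2sm_{ij})^d$ for all $i,j$. Then $f-\sum_jc_jm_j^d$ is realizable over $k$.*

*Proof.* Choose a positive integer $R$ so divisible that
$$r_j=\frac{c_jR^d}{\lambda},\qquad K_{ij}=\frac{R}{2sm_{ij}}$$
are integers and every $K_{ij}L_i$ is very ample. The hypothesis says that $r_j\le(K_{ij}L_i)^d$.

Fix $i$ and $j$. By Bertini's theorem, $d$ general members of $|K_{ij}L_i|$ meet in $(K_{ij}L_i)^d$ distinct smooth points of $X$. Blow up $r_j$ of these points, and let $E$ be the total exceptional divisor.

Every irreducible curve in $X$ meets one of the $d$ members properly. Its degree with respect to $K_{ij}L_i$ is therefore at least the sum of its multiplicities at the chosen points. So $K_{ij}L_i-E$ is nef. Since $aL_i-E$ is ample for $a\gg0$, the divisor $2K_{ij}L_i-E$ is ample.

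Ampleness is open in families, and the space of $r_j$-tuples of distinct smooth points is irreducible. So a general $r_j$-tuple has this property for all $i$ at once. Choose disjoint general tuples for $j=1,\dots,s$ and blow them all up. Let $E^{(j)}$ be the exceptional divisor over the $j$-th tuple. The $\mathbb Q$-divisors
$$L_i'=L_i-\sum_j\frac{m_{ij}}RE^{(j)}=\frac1s\sum_j\Big(L_i-\frac{E^{(j)}}{2K_{ij}}\Big)$$
are averages of pullbacks of ample $\mathbb Q$-divisors, so they are semiample. Finally,
$$\lambda\Big(\sum_ix_iL_i'\Big)^d=f-\lambda\sum_j\frac{r_j}{R^d}\,m_j^d=f-\sum_jc_jm_j^d.\qquad\square$$

Since $\mathbb V_n^d(k)$ is closed, Lemma 8 shows that every form of ample type lies in the closure of an open set of volume polynomials. By density, $\mathbb V_n^d(k)$ is the closure of its interior.

Now let $f$ be a rational interior point. Volume polynomials have nonnegative coefficients, so $f(\mathbf e_i)>0$ for all $i$. For small $\varepsilon>0$, the forms $f+\sum c_jm_j^d$ with $0<c_j<\varepsilon$ make up an open set of volume polynomials. One of them, say $f'$, has ample type.

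The corresponding $c_j$ are rational, and $f'(\mathbf e_i)\ge f(\mathbf e_i)$. Taking $\varepsilon\le\min_{i,j}f(\mathbf e_i)/(2sm_{ij})^d$, we may apply Lemma 8 to $f'$. It shows that $f$ is realizable. $\square$

## 6. The operator statements

Let $\Pi=\mathbb P^2(\mathbb F_p)$ and $\operatorname{char}k=p$. Then $f_\Pi$ is realizable over $k$, by the construction used in [GHMSW, Example 5.5]. Namely, the points of $\Pi$, viewed as linear forms, embed $k^3$ in $k^n$; take the closure in $(\mathbb P^1)^n$. Its projection to three factors is birational for a basis and is not dominant otherwise. So the $n$ hyperplane classes have volume polynomial $f_\Pi$.

*Proof of Theorem C.* (1)⇒(3). Let $e=\deg g$. If $d<e$, the image is zero. Otherwise $g$ maps $\mathbb V_n^d(k)$ into $\mathbb V_n^{d-e}(k)=\mathbb V_n^{d-e}(k')$ by [GHMSW, Corollary 1.4]. As a map between spaces of forms, $g$ is dual to multiplication by $g$, which is injective. So $g$ is surjective, and hence open. It therefore maps rational interior points to rational interior points, and these are realizable by Theorem B.

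(3)⇒(2). By Theorem B, the rational interior points are dense in $\mathbb V_n^d(k)$.

(2)⇒(1). Suppose that $\operatorname{char}k=p>0$ and $\operatorname{char}k'=0$. Let $c\,\partial^\alpha$ be a nonzero term of $g$, let $y$ be new variables, and let $\Pi=\mathbb P^2(\mathbb F_p)$. The product $(x^\alpha/\alpha!)f_\Pi(y)$ is a volume polynomial over $k$, realized on a product of varieties. The operator $g$ maps it to $c\,f_\Pi(y)$, which contradicts Theorem A. So the characteristics agree, and $g$ is a covolume polynomial by [GHMSW, Corollary 1.4]. $\square$

*Proof of Corollary D.* We have $g_p(x_1\cdots x_n)=f_\Pi$. This form is realizable in characteristic $p$, and in particular it is Lorentzian. The two preservation statements follow from the theorems of [GHMSW] and [RSW] quoted in §1. On the other hand, $x_1\cdots x_n$ is a volume polynomial in characteristic zero and $f_\Pi$ is not. This proves (1).

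Since $\mathbb V_n^3(\mathbb C)$ is closed, Theorem A gives a neighbourhood of $f_\Pi$ disjoint from it. By Theorem B, this neighbourhood meets the interior of $\mathbb V_n^3(\overline{\mathbb F}_p)$. This proves (2). $\square$

## References

- [F] J. Forster, *A linear lower bound on the unbounded error probabilistic communication complexity*, J. Comput. System Sci. 65 (2002).
- [G] L. Grund, *Algebraic matroids with non-algebraic duals exist in any positive characteristic*, arXiv:2611.26429.
- [GHMSW] L. Grund, J. Huh, M. Michałek, H. Süss, B. Wang, *Linear operators preserving volume polynomials*, arXiv:2506.22415.
- [H] J. Huh, *Milnor numbers of projective hypersurfaces and the chromatic polynomial of graphs*, J. Amer. Math. Soc. 25 (2012).
- [HHMWW] D. Huang, J. Huh, M. Michałek, B. Wang, S. Wang, *Realizations of homology classes and projection areas*, arXiv:2505.08881.
- [HMWX] J. Huh, M. Michałek, B. Wang, J. Xiao, *Correlation inequalities for volume polynomials*, arXiv:2610.34562.
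- [IN] H. Izeki, S. Nayatani, *Combinatorial harmonic maps and discrete-group actions on Hadamard spaces*, Geom. Dedicata 114 (2005).
- [KLM] M. Kapovich, B. Leeb, J. Millson, *Convex functions on symmetric spaces, side lengths of polygons and stability inequalities for weighted configurations at infinity*, arXiv:math/0311486.
- [L] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.
- [RSW] J. Ross, H. Süss, T. Wannerer, *Dually Lorentzian polynomials*, preprint, 2023.
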